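\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{definition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}

\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\g}{\mathfrak g}
\newcommand{\cB}{\mathcal B}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\sC}{\mathsf C}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sK}{\mathsf K}
\newcommand{\sS}{\mathsf S}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
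\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{On Hitchin's Connection in Every Rank and Genus.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
In this paper we write down Hitchin's connection in closed algebraic form for every simple group, every level and every curve of genus $g\geq 2$.

Let $G$ be a simple, simply connected complex group and let $\mathcal C\to S$ be a family of smooth projective curves. The Picard group of the stack of $G$-bundles on a fibre has a positive generator $\cL$. For $k\geq1$ the sections of $\cL^k$ form a vector bundle $\cV_k$ on $S$. Its flat projective connection comes from a heat operator, whose existence is proved by a cohomological argument (\cite{Hi}, \cite{F1}).

For $G=SL_2$ and the curves $y^2=\prod_{i=1}^6(x-z_i)$, van Geemen and de Jong computed this operator (\cite{GJ}, Theorem 4.5.2). They found the connection
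$$
\dd-\frac1{k+2}\sum_{i\neq j}M_{ij}\frac{\dd z_i}{z_i-z_j},
$$
where the $M_{ij}$ are second order operators acting on forms of degree $k$ in four variables. Their theorem can be read in two ways. It presents the heat operator as a polynomial differential operator on a fixed space, depending rationally on the branch points. It also presents the connection by finite matrices on a fixed space of polynomials. We extend both statements to all $G$ and $g$.

\subsection{}\label{setup}
Let $\la\,,\ra$ be the invariant form on $\g={\rm Lie}(G)$ for which long roots have square length $2$. Let $\{X_a\}$ be an orthonormal basis and $h$ the dual Coxeter number. We fix a faithful representation $G\subset SL(V)$ of dimension $r$ and define $\nu$ by $\tr(XY)=\nu\la X,Y\ra$. We write $\pr:\End(V)\to\g$ for the orthogonal projection with respect to the trace form. For $G=SL(V)$ one has $h=r$ and $\nu=1$, and $\pr$ takes the traceless part.

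Our curves are given as connected covers $x:C\to\PP^1$ of degree $d$, with $n=2g+2d-2$ simple ramification points $p_i$ lying over distinct points $z_i\in\CC$. The base $S$ is \'etale over the space of the $z_i$. We may assume given a theta characteristic $\kappa$ with $H^0(\kappa)=0$, coordinates $t_i$ at $p_i$ with $t_i^2=x-z_i$, and generators $\sqrt{\dd t_i}$ of $\kappa$.

This is no restriction. For $d=2g+1$ every curve occurs, and $S$ is smooth over the moduli stack of curves because $H^1(x^*T_{\PP^1})=0$. So any family is, \'etale locally, a pull-back of one of ours.

\subsection{}\label{formula}
Here is the first formula. Let $W=\CC^{rd}$. Let $\cQ$ be the affine variety of quadruples
$$
u,u'\in\Hom(V,W),\quad v,v'\in\Hom(W,V),\qquad vu=v'u'=0,\quad vu'=v'u=1.
$$
For $T\in\End(W)$ we denote by $T^{(j)}$ the tangent vector $(Tu_j,Tu'_j,-v_jT,-v'_jT)$ to the $j$-th factor of $\cQ^n$. For $X\in\g$ and $Y\in\End(W)$ put
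\begin{align*}
A_i&=\tfrac14(u_i'v_i-u_iv_i'),\qquad\qquad B_i=\sum_{j\neq i}\frac{A_j}{z_i-z_j},\\
T_{ji}(Y)&=\frac{Y}{z_j-z_i}+\frac{u_j\pr(v_jYu_j)v_j}{(z_j-z_i)^2},\\
\gamma_i(X)&=\pr\big(Xv_i'B_iu_i-v_iB_iu_i'X+4\,v_iB_iu_iXv_iB_iu_i\big),\\
Z_i(X)&=u_iXv_iB_i(\tfrac34+A_i)^{-1}-(\tfrac34-A_i)^{-1}B_iu_iXv_i-u_i'Xv_i'-u_i\gamma_i(X)v_i .
\end{align*}
These are polynomials on $\cQ^n$, since $(\frac34\mp A_i)^{-1}=\frac43\pm2A_i+\frac83A_i^2$. They give vector fields on $S\times\cQ^n$:
\begin{align*}
L_i&=\frac{\partial}{\partial z_i}+\sum_{j\neq i}\Big(T_{ij}(A_j)^{(i)}-T_{ji}(A_i)^{(j)}\Big),\\
J_i(X)&=Z_i(X)^{(i)}+\sum_{j\neq i}T_{ji}(u_iXv_i)^{(j)}.
\end{align*}

Let $\theta$ be the section of $\cL^\nu$ which vanishes at the bundles $E$ with $H^0(E_V\otimes\kappa)\neq0$. We identify the locus $\theta\neq0$ with the quotient by $GL(W)\times G^n$ of a closed subvariety $\cZ\subset S\times\cQ^n$, and we give equations for $\cZ$ (Proposition \ref{image}). Theorem \ref{main} says that, in the trivialization $\theta^{k/\nu}$ of $\cL^k$, Hitchin's heat operator in the direction $\partial/\partial z_i$ is
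\begin{equation}\label{D}
D_i=L_i+\frac k\nu\sum_{j\neq i}\frac{\tr(A_iA_j)}{z_i-z_j}
-\frac1{4(k+h)}\sum_a\Big(J_i(X_a)^2-k\la X_a,\gamma_i(X_a)\ra\Big).
\end{equation}
The only denominators in this formula are the $z_i-z_j$. It involves no periods, theta functions or Green's kernels, and it is the same for all covers of degree $d$ branched at the $z_i$. The global sections of $\cL^k$ are singled out by one explicit differential equation (Proposition \ref{sections}). For $SL_r$ this equation is $J_1(X)^{k+1}f=0$, with $X$ nilpotent of rank one. Bundles with any fixed determinant are covered as well (\ref{degree}).

\subsection{}
The second formula gives matrices. Let $U_k$ be the space of polynomials in $g\dim G$ variables having degree at most $k$ in each variable. In Theorem \ref{matrices} we embed $\cV_k$ in $U_k\otimes\cO_S$ and determine the linear equations of the image. We then show that Hitchin's connection is the restriction of
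$$
\dd-\frac1{k+h}\sum_iM_i\,\dd z_i,\qquad M_i\in\End(U_k)\otimes\cO_S .
$$
Each $M_i$ is an explicit finite sum, built from the structure constants of $\g$ and Taylor coefficients of algebraic differentials of the third kind on $C$.

One feature of \cite{GJ} is not recovered. Our $M_i$ are algebraic functions on $S$, and we do not claim that they can be put in the form $\sum_jM_{ij}/(z_i-z_j)$ with constant $M_{ij}$. Also, nothing is asserted about flatness away from $\cZ$ and $\cV_k$.

\subsection{}
We compare this with earlier work. Laszlo \cite{La} identified Hitchin's connection with the one defined by the Sugawara construction in \cite{TUY}. Bernard \cite{Be} described the latter by Poincar\'e series in a Schottky uniformization. Felder \cite{Fe} expressed it, in arbitrary local coordinates, through a dynamical $r$-matrix. This is a Green's kernel of the adjoint bundle, which still has to be determined in each chart (see also \cite{Ab}).

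In genus at least two, the formulas known to us in which no such kernel or series remains concern $SL_2$. They are those of \cite{GJ} and \cite{GT} in genus two, and those of Enriquez and Felder \cite{EF} and of Enriquez and Rubtsov \cite{ER} in any genus, which use Riemann's theta function. The paper \cite{ER} is the closest to our Section \ref{secmat}. It maps conformal blocks to polynomials in $3g$ Hecke parameters, and it lists the case of $SL_r$ as an open problem. The way we eliminate currents in that section is the method of \cite{Fe}.

Section \ref{secheat} is a review, apart from the comparison with \cite{GJ}. In Section \ref{secfuchs} we use the nonabelian Szeg\H o kernel and the connection that it defines (\cite{Fay}, \cite{BB}). For line bundles, the passage from this kernel to a Fuchsian system and its tau function is due to Korotkin \cite{Ko}. Heat operators are known to quantize isomonodromic deformations (\cite{LO}, \cite{BF}), which accounts for the Schlesinger Hamiltonian in (\ref{D}). The new point is that the Sugawara operator closes on the first order jets of the Szeg\H o kernel at the ramification points.

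\section{The heat operator}\label{secheat}

\subsection{Introduction}
We recall how loop algebras act on the determinant bundle (cf.\ \cite{BS}), in order to fix all signs and constants. This gives a description of Hitchin's heat operator which can be evaluated in coordinates.

\subsection{The determinant bundle}

\subsubsection{Notation}
Let $\cB\to S$ be the stack of $G$-bundles. For a bundle $E$ put $F=E_V\otimes\kappa$. The line bundle $(\det R\Gamma F)^{-1}$ is isomorphic to $\cL^\nu$, locally on $S$ (\cite{KNR}, \cite{LS}). Its canonical section is $\theta$. The divisor $\Theta$ of $\theta$ does not contain the trivial bundle. Away from $\Theta$ we use $\theta^{k/\nu}$, defined locally up to a root of unity, as a generator of $\cL^k$.

Let $\hB\to\cB$ classify bundles with formal frames at all $p_i$. Local sections of $\cL^k$ on $\cB$ are the sections on $\hB$ which are invariant under change of frames. Write
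$$
H=\bigoplus_iV((t_i))=H_-\oplus H_+,\qquad H_+=\bigoplus_iV[[t_i]],
$$
with $H_-$ the space of polar parts. The sections of $F$ on $C-\{p_1,\dots,p_n\}$ form a subspace $\cW\subset H$, and the projection $\pi_-:\cW\to H_-$ computes $R\Gamma F$. Away from $\Theta$, the space $\cW$ is the graph of a map $\Gamma:H_-\to H_+$.

\subsubsection{Vector fields and their lifts}\label{lifts}
Let $\xi$ be an element of $\g((t_i))$, or the operator
$$
\ell_i=\frac1{2t_i}\frac{\dd}{\dd t_i}-\frac1{4t_i^2},
$$
which is the Lie derivative along $\dd/\dd x$ on half-forms. Regluing the formal disc at $p_i$ by $1+\epsilon\xi$ defines a vector field $\hat\xi$ on $\hB$, which moves $\cW$ to $(1+\epsilon\xi)\cW$. For $\xi=\ell_i$ the expansion of $x$ at $p_i$ becomes $z_i+\epsilon+t_i^2$, so $\hat\ell_i$ lies over $\partial/\partial z_i$.

Write $\xi$ in blocks. The block $\xi_{-+}:H_+\to H_-$ has finite rank. The maps $1+\epsilon\xi$ and $1+\epsilon\xi_{--}$ identify the deformed complex with
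$$
\pi_-+\epsilon\,\xi_{-+}\pi_+:\cW\longrightarrow H_- .
$$
A perturbation of finite rank does not change the determinant line. So $\hat\xi$ lifts to a first order operator on $\cL^\nu$, and hence to an operator $\rho(\xi)$ on $\cL^k$, on all of $\hB$. The perturbation multiplies $\theta$ by $\det(1+\epsilon\xi_{-+}\Gamma)$. Thus in the trivialization $\theta^{k/\nu}$ we have
\begin{equation}\label{rho}
\rho(\xi)=\hat\xi+\frac k\nu\,\chi(\xi),\qquad\chi(\xi)=\tr(\xi_{-+}\Gamma).
\end{equation}
From $\hat\xi\,\Gamma=\xi_{+-}+\xi_{++}\Gamma-\Gamma\xi_{--}-\Gamma\xi_{-+}\Gamma$ one gets
$$
[\rho(\xi),\rho(\eta)]=-\rho([\xi,\eta])+\frac k\nu\tr(\eta_{-+}\xi_{+-}-\xi_{-+}\eta_{+-}).
$$
In particular, operators at different points commute. At the point $p_i$ put $X(m)=-\rho(Xt_i^m)$. As $\g$ consists of traceless matrices, we find
\begin{equation}\label{comm}
\begin{split}
[Y(m),X(l)]&=[Y,X](m+l)+mk\la Y,X\ra\delta_{m+l,0},\\
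[Y(m),\rho(\ell_i)]&=\tfrac m2\,Y(m-2).
\end{split}
\end{equation}

\subsection{The Sugawara operator}

\begin{prop}\label{sug}
The operators
$$
\widehat D_i=\rho(\ell_i)-\frac1{4(k+h)}\sum_a\rho(X_a/t_i)^2
$$
preserve the local sections of $\cL^k$ on $\cB$, and they define Hitchin's projective heat operator. For $G=SL_2$ and $g=2$ they define the operator of \cite{GJ}.
\end{prop}

\begin{proof}
Let $\sigma$ be killed by all $Y(m)$ with $m\geq0$. We use (\ref{comm}) and $\sum_a[X_a,[X_a,Y]]=2hY$ to get
$$
Y(1)\rho(\ell_i)\sigma=\tfrac12Y(-1)\sigma,\qquad
Y(1)\sum_aX_a(-1)^2\sigma=2(k+h)Y(-1)\sigma .
$$
For $m=0$ and $m\geq2$, the operator $Y(m)$ kills both $\rho(\ell_i)\sigma$ and $\sum_aX_a(-1)^2\sigma$. So $\widehat D_i\sigma$ is invariant, and we have a heat operator. On a cotangent vector $\phi\in H^0(\ad E\otimes\Omega^1_C)$ its second order part takes the value
$$
-\frac1{2(k+h)}\Res_{p_i}\frac{\la\phi,\phi\ra}{\dd x}.
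$$
This is Hitchin's symbol, constant included (cf.\ \cite{La}). Unless $G=SL_2$ and $g=2$, the moduli space of regularly stable bundles on $C$ has no nonzero vector fields and no nonconstant functions (\cite{Hi}, \cite{F1}). A projective heat operator is then determined by its symbol.

Now let $G=SL_2$ and $g=2$. Versal families of simple semistable bundles are \'etale over the moduli space $\PP^3$, and they cover all but $16$ points (\cite{GJ}, 2.5.4, 2.5.5, 2.6.1). So our operator is regular on $\PP^3$. The construction above, applied to the diagonal torus with $0$ in place of $h$, gives the unique heat operator on the Jacobian. By the computation in \cite{GJ}, 2.6.2, our symbol along the Kummer surface is therefore $k/(k+2)$ times the abelian one. The operator of \cite{GJ} has the same property (2.6.9 there). Both symbols are multiples of Hitchin's tensor, so they are equal.

By \cite{GJ}, 2.6.4, it remains to see that our operator is projectively invariant under tensoring with a line bundle of order two. The translated operator is built from other lifts of the same $\hat\xi$. The difference is thus of first order, and its symbol is a vector field on $\PP^3$ induced by $\sum_a\varphi_a\widehat{X_a/t_i}$, with $\varphi_a$ regular on $\hB$. At $E=L\oplus L^{-1}$ the differential of an equation of the Kummer surface vanishes on $H^1(\ad E)$. Indeed, this is clear on $H^1(\cO_C)$, and on $H^1(L^{\pm2})$ it follows from invariance under $\CC^*\subset{\rm Aut}(E)$. So the vector field is tangent to the Kummer surface. It then fixes the $16$ nodes, and is zero.
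\end{proof}

\subsubsection{Long root vectors}
By a long root vector we mean a conjugate $X$ of a highest root vector. It satisfies $[X,[X,Y]]=-2\la X,Y\ra X$. For invariant $\sigma$ and $l\geq1$, the relations (\ref{comm}) then give
\begin{equation}\label{null}
Y(l)X(-1)^m\sigma=\delta_{l,1}\,m(k-m+1)\la X,Y\ra X(-1)^{m-1}\sigma .
\end{equation}

\begin{lem}\label{integrable}
Fix the curve $C$ and a long root vector $X$. A section $\sigma$ of $\cL^k$ on $\cB-\Theta$ extends to $\cB$ if and only if $X(-1)^{k+1}\sigma=0$.
\end{lem}

\begin{proof}
Let $X^-$ be an opposite root vector with $\la X,X^-\ra=1$. The elements $X/t$ and $X^-t$ generate the Lie algebra of a subgroup $SL_2\subset G((t))$. Pull $\cL^k$ back along an orbit map $SL_2\to\hB$, and trivialize it by means of $\rho$. A global section $\sigma$ becomes a holomorphic function on $SL_2$. By (\ref{comm}) it is a highest weight vector of weight $k$ for translations. The Borel--Weil theorem gives $X(-1)^{k+1}\sigma=0$.

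Conversely, suppose that $\sigma$ has a pole of order $m>0$ along a prime divisor. If $\widehat{X/t}$ were tangent to its preimage in $\hB$, the same would hold for the Lie algebra generated by $X/t$ and $\g[[t]]$. This algebra is $\g((t))$, which maps onto $H^1(\ad E)$, a contradiction. Hence $X(-1)^{k+1}\sigma$ has a pole of order $m+k+1$, and is not zero.
\end{proof}

\section{The Fuchsian system and the Hitchin connection}\label{secfuchs}

\subsection{}
To a bundle outside $\Theta$ we attach a Fuchsian system on $\PP^1$ with residues $A_i$. This system expresses all jets of the Szeg\H o kernel at the $p_i$ in terms of a point of $\cQ^n$. We then compute the operators $\rho(\xi)$ in these coordinates.

\subsection{The Szeg\H o kernel}

\subsubsection{Flat frames}
Let $E\notin\Theta$ and put $F^\vee=F^*\otimes\Omega^1_C$. Since $F$ has no cohomology, $F\boxtimes F^\vee$ has a unique meromorphic section $\sS(p,q)$ whose only pole is a simple one along the diagonal, with residue $1$. In a local coordinate and a frame of $E$ we write
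$$
\sS(t,\tau)=\frac1{t-\tau}+R(t,\tau),\qquad R(t,\tau)=\sum R_{lm}t^l\tau^m .
$$
A change of frame $\varphi(t)$ replaces $R(t,t)$ by $\varphi R(t,t)\varphi^{-1}+\varphi'\varphi^{-1}$. Under a change of coordinate $R(t,t)$ transforms as a one form. So $\dd-\pr R(t,t)\dd t$ is a holomorphic connection on $E$. Its horizontal frames will be called flat. A flat formal frame at $p_i$ is determined by its value at $p_i$.

Expanding $\sS$ in $\tau$ at $p_i$, we see that the $p_i$-component of $\Gamma(t_i^{-m-1})$ is $\sum_lR_{lm}t_i^l$. As $\ell_i(1)=-\frac14t_i^{-2}$ and $\ell_i(t_i)=\frac14t_i^{-1}$, we obtain
\begin{equation}\label{chi}
\chi(X/t_i)=\tr(XR_{00}),\qquad\chi(\ell_i)=\tfrac14\tr(R_{10}-R_{01}).
\end{equation}

\subsubsection{Coordinates}
Write $\infty$ for the polar divisor of $x$. The space $H^0(F(\infty))$ has dimension $rd$. Let $\cZ\to S$ classify bundles $E\notin\Theta$, together with a point in each fibre $E_{p_i}$ and an isomorphism $W\cong H^0(F(\infty))$. These data have no automorphisms, so $\cZ$ is a smooth algebraic space, and
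$$
\cB-\Theta=[\cZ/(GL(W)\times G^n)].
$$

The kernel $(x(p)-x(q))\sS(p,q)$ is a regular section of $F(\infty)\boxtimes F^\vee(\infty)$. Therefore
\begin{equation}\label{factor}
(x(p)-x(q))\,\sS(p,q)=\sv(p)\su(q),
\end{equation}
where $\sv:W\otimes\cO_C\to F(\infty)$ is evaluation and $\su\in W\otimes H^0(F^\vee(\infty))$. In the flat frame at $p_i$, with $t=t_i$, we expand
$$
\su=u_i+u_i't+u_{(2)}t^2+\dots,\qquad\sv=v_i+v_i't+v_{(2)}t^2+\dots .
$$
Then (\ref{factor}) reads $\sv(t)\su(\tau)=t+\tau+(t^2-\tau^2)R(t,\tau)$. Comparing coefficients shows that $(u_i,u_i',v_i,v_i')\in\cQ$, and that
\begin{equation}\label{R1}
\begin{gathered}
R_{00}=v_{(2)}u_i=-v_iu_{(2)},\\
R_{10}=v_{(3)}u_i=-v_i'u_{(2)},\qquad R_{01}=v_{(2)}u_i'=-v_iu_{(3)} .
\end{gathered}
\end{equation}
These relations hold in any frame. We have defined a morphism
$$
\iota:\cZ\longrightarrow S\times\cQ^n .
$$
Note that $A_i$ acts as $-\frac14$ on the image of $u_i$, as $\frac14$ on the image of $u_i'$, and as $0$ on the complementary subspace $\ker v_i\cap\ker v_i'$.

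\begin{lem}\label{fuchs}
Put $A(x)=\sum_jA_j/(x-z_j)$. Then $\sum_jA_j=0$. In flat frames, and with $\kappa$ trivialized by $\sqrt{\dd x}$, we have
$$
\frac{\dd\su}{\dd x}=A(x)\su,\qquad\frac{\dd\sv}{\dd x}=-\sv A(x).
$$
\end{lem}

\begin{proof}
Let $q_1,\dots,q_d$ be an unramified fibre. By (\ref{factor}) we have $\sv(q_l)\su(q_m)=\delta_{lm}$. So the square matrix $\Psi=(\su(q_1),\dots,\su(q_d))$ is invertible, and the rows of its inverse are the $\sv(q_l)$. This also holds over $\infty$, where $\sqrt{\dd x}$ generates $\kappa(\infty)$. Analytic continuation multiplies $\Psi$ on the right by constant matrices. Thus $\dd\Psi\,\Psi^{-1}$ is a holomorphic one form on $\PP^1-\{z_1,\dots,z_n\}$.

Near $z_i$, separate the even and odd parts of $\su(t_i)$. Up to a constant factor on the right this gives
$$
\Psi=\Psi_0(x)\,(x-z_i)^{{\rm diag}(-1/4,\,1/4,\,0,\dots,0)},\qquad
\Psi_0(z_i)=(u_i,u_i',\su(q_3),\dots,\su(q_d)),
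$$
where $\Psi_0$ is holomorphic and $q_3,\dots,q_d$ are the other points over $z_i$. By (\ref{factor}), $\Psi_0(z_i)$ has an inverse, with rows $v_i',v_i,\sv(q_3),\dots,\sv(q_d)$. So the one form has a simple pole at $z_i$ with residue $A_i$.
\end{proof}

\subsubsection{The higher jets}
In the coordinate $t=t_i$ and the generator $\sqrt{\dd t}$, the lemma says that
\begin{equation}\label{ode}
\ell_i\su=A(z_i+t^2)\su,\qquad\ell_i\sv=-\sv A(z_i+t^2).
\end{equation}
Here $A(z_i+t^2)=A_it^{-2}+B_i+O(t^2)$. The matrices $\frac m2-\frac14\pm A_i$ are invertible for $m\geq2$. Hence, for any point of $S\times\cQ^n$, the equations (\ref{ode}) have unique power series solutions $\su_i(t)$, $\sv_i(t)$ beginning with $u_i+u_i't$ and $v_i+v_i't$. They converge, and their coefficients are regular functions on $S\times\cQ^n$. The first step of the recursion is
\begin{equation}\label{two}
u_{(2)}=(\tfrac34-A_i)^{-1}B_iu_i,\qquad v_{(2)}=-v_iB_i(\tfrac34+A_i)^{-1}.
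\end{equation}
Together with (\ref{R1}) this gives, on $\cZ$,
\begin{equation}\label{R2}
R_{00}=-2v_iB_iu_i,\qquad R_{10}=-v_i'B_iu_i,\qquad R_{01}=-v_iB_iu_i'.
\end{equation}

\begin{prop}\label{image}
The morphism $\iota$ is a closed embedding. Its image is the set of points satisfying the following conditions.
\begin{enumerate}
\item $\sum_iA_i=0$, and $\pr(v_iB_iu_i)=0$ for all $i$.
\item Let $I$ be a $G$-invariant form of degree $m$ on $\Hom(V,W)$. Then the $n$ series $I(\su_i(t_i))$ are the expansions of a single section of $\kappa(\infty)^m$.
\item The $n$ series $\su_i(t_i)\sv_i(t_i)/2t_i$ are the expansions of a single rational function $\Pi$ on $C$, regular outside the $p_i$, whose sum over the fibres of $x$ is $1_W$.
\end{enumerate}
\end{prop}

In (2) it is enough to take generators of the ring of invariants. For $SL_r$ these are the maximal minors. The conditions are polynomial equations. Indeed, a collection of series comes from a global section of a line bundle precisely when its residue pairing vanishes with every section of the Serre dual bundle on $C-\{p_1,\dots,p_n\}$, and that global section depends linearly on the series.

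\begin{proof}
The conditions hold on $\cZ$, by Lemma \ref{fuchs} and (\ref{R2}), with $\Pi=\su\sv/\dd x$. We construct the inverse map.

Start from a point satisfying the conditions. Continue the solutions $\su_1\varphi$, $\varphi\in G$, analytically over $C^\circ=C-x^{-1}\{z_1,\dots,z_n\}$. All the resulting local solutions take injective values, and by (2) they have the same invariants. The $G$-orbits of injective maps $V\to W$ are closed, so they are separated by invariants. Hence two of these solutions differ by an element of $G$, which is constant because of the differential equation. They are therefore the horizontal frames of a flat $G$-bundle $E$ on $C^\circ$. For the same reason $\su_i$ is such a frame near $p_i$, and we use it to extend $E$ over $p_i$.

By (\ref{ode}) we have $\sv_i\su_i=2t_i$. So $\Pi$ is a projector of rank $r$ with the same image as $\su$. By (3), $W$ is the direct sum of these images over an unramified fibre, and the values of $\Pi$ are the corresponding projections. The system $A(x)$ is non-resonant at $z_i$. The two sheets through $p_i$ account for the eigenspaces of its local monodromy with eigenvalues $\pm\sqrt{-1}$. The other sheets give an invariant complement. So on those sheets $\su$ is single valued and holomorphic, and its values over $z_i$ span $\ker A_i$. Thus $E$ extends to a flat bundle on $C$.

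Consider the map
$$
x_*F(\infty)\longrightarrow W\otimes\cO_{\PP^1},\qquad
\sigma\longmapsto\sum_{x(q)=x}\su(q)\sigma(q)/\dd x .
$$
It is an isomorphism away from the $z_i$. At $z_i$ it sends the local sections $1$ and $t_i$ to $u_i'$ and $u_i$, and the other sheets onto $\ker A_i$. So it is an isomorphism everywhere. It follows that $x_*F\cong\cO(-1)^{rd}$, that $E\notin\Theta$, and that $W\cong H^0(F(\infty))$.

The evaluation map $\sv$ is inverse to $\su$ on unramified fibres. Hence $\sv(p)\su(q)/(x(p)-x(q))$ is the Szeg\H o kernel. Moreover $\su\sv=\Pi\,\dd x$, so $\sv$ has the expansion $\sv_i$ at $p_i$.

It remains to see that our horizontal frames are flat. In these frames $\pr R(t,t)\dd t$ is a global section of $\ad E\otimes\Omega^1_C$. The derivation of (\ref{R2}) applies, so by (1) this section vanishes at all $p_i$. Since $\Omega^1_C(-\sum p_i)=x^*\cO(-2)$, it defines a map $x_*F\to x_*F(-2)$, which must be zero.

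This construction is inverse to $\iota$, and it depends holomorphically on the point. So $\iota$ is an analytic, and hence an algebraic, isomorphism onto the reduced subvariety defined by the conditions.
\end{proof}

\subsection{The Hitchin connection}

\begin{thm}\label{main}
Let $G$, $g\geq2$ and $k\geq1$ be arbitrary. The vector fields $L_i$ and $J_i(X)$ of \ref{formula} are tangent to $\cZ$. Write a local section of $\cL^k$ on $\cB-\Theta$ as $\theta^{k/\nu}f$, and view $f$ as a function on $\cZ$. Then Hitchin's heat operator in the direction $\partial/\partial z_i$ is
$$
\theta^{k/\nu}f\longmapsto\theta^{k/\nu}D_if,
$$
with $D_i$ given by (\ref{D}).
\end{thm}

\begin{proof}
Take a point of $\cZ$, with its flat frames, and deform it by $\xi=\ell_i$ or $\xi=X/t_i$. We first compute the variation $\delta$ of the coordinates, and then apply Proposition \ref{sug}.

\smallskip\noindent
{\it The deformed kernel.} Put $Y=-A_i$ if $\xi=\ell_i$, and $Y=u_iXv_i$ if $\xi=X/t_i$. On $C-\{p_1,\dots,p_n\}$ consider
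$$
\tilde\su=\Big(1+\frac{\epsilon Y}{x-z_i}\Big)\su,\qquad
\tilde\sv=\sv\Big(1-\frac{\epsilon Y}{x-z_i}\Big).
$$
These have no pole at the points $q\neq p_i$ over $z_i$, because $Y\su(q)=0$ and $\sv(q)Y=0$. After regluing, their expansions at $p_i$ differ from those of $\su$, $\sv$ as follows. For $\xi=\ell_i$, equation (\ref{ode}) gives
\begin{equation}\label{varL}
\delta\su=\sum_{j\neq i}\frac{A_j}{x-z_j}\,\su,\qquad
\delta\sv=-\sv\sum_{j\neq i}\frac{A_j}{x-z_j}.
\end{equation}
For $\xi=X/t_i$, with $t=t_i$, we get
\begin{equation}\label{varJ}
\delta\su=\frac{Y\su}{t^2}-\frac{\su X}t,\qquad
\delta\sv=\frac{X\sv}t-\frac{\sv Y}{t^2}.
\end{equation}
The latter series are regular too, since $Yu_i=0$, $Yu_i'=u_iX$, $v_iY=0$ and $v_i'Y=Xv_i$. So $\tilde\su$ and $\tilde\sv$ are global sections of the deformed bundles. The product $\tilde\sv(p)\tilde\su(q)$ agrees with $\sv(p)\su(q)$ where $x(p)=x(q)$. Dividing it by $x(p)-x(q)$ therefore gives the deformed Szeg\H o kernel.

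\smallskip\noindent
{\it Restoring flatness.} The deformed frames need not be flat. We correct them without changing their values at the $p_j$. A change of frame $1+\epsilon(\gamma t_j+O(t_j^2))$ adds $\gamma$ to $\delta R_{00}$, and it moves the $j$-th quadruple by $(-u_j\gamma v_j)^{(j)}$. So we must take
$$
\gamma=-\pr(\delta R_{00}).
$$
Suppose that at $p_j$ we have $\delta\su=M(x)\su$ and $\delta\sv=-\sv M(x)$, with $M$ holomorphic at $z_j$. By (\ref{R1}), $\delta R_{00}=-v_jM'(z_j)u_j$. The corrected variation of the $j$-th quadruple is then
$$
\Big(M(z_j)-u_j\pr\big(v_jM'(z_j)u_j\big)v_j\Big)^{(j)}.
$$
For $j\neq i$ we have $M=Y/(x-z_i)$, and we obtain $T_{ji}(Y)^{(j)}$. For $\xi=\ell_i$ at $p_i$, we obtain $\sum_{j\neq i}T_{ij}(A_j)^{(i)}$ from (\ref{varL}). So $\ell_i$ produces the tangent vector $L_i$ to $\cZ$.

For $\xi=X/t_i$ at $p_i$, we read off from (\ref{varJ}) that
\begin{align*}
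\delta u_i&=Yu_{(2)}-u_i'X,&\delta u_i'&=Yu_{(3)}-u_{(2)}X,\\
\delta v_i&=Xv_i'-v_{(2)}Y,&\delta v_i'&=Xv_{(2)}-v_{(3)}Y,
\end{align*}
and that $\delta v_{(2)}=Xv_{(3)}-v_{(4)}Y$. By (\ref{R1}), this moves the quadruple by
$$
\big(-u_iXv_{(2)}-u_i'Xv_i'-u_{(2)}Xv_i\big)^{(i)},
$$
and
$$
\delta R_{00}=XR_{10}-R_{01}X-R_{00}XR_{00}.
$$
Now (\ref{R2}) shows that $-\pr(\delta R_{00})=\gamma_i(X)$. By (\ref{two}), the corrected variation is $Z_i(X)^{(i)}$. So $X/t_i$ produces the tangent vector $J_i(X)$ to $\cZ$.

\smallskip\noindent
{\it The operator.} Consider functions on $\hB-\Theta$ which depend on the frames only through their values at the $p_j$. We have shown that on such functions, at flat frames, $\hat\ell_i$ and $\widehat{X/t_i}$ act as $L_i$ and $J_i(X)$. The function $f$ is of this kind. So is $\widehat{X/t_i}\,f$, because $[t_i\g[[t_i]],X/t_i]\subset\g[[t_i]]$. Therefore $(\widehat{X/t_i})^2f=J_i(X)^2f$ at flat frames.

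By (\ref{chi}) and (\ref{R2}), at flat frames we also have
$$
\chi(\ell_i)=\tr(A_iB_i),\qquad\chi(X/t_i)=0,
$$
$$
\widehat{X/t_i}\,\chi(X/t_i)=\tr(X\,\delta R_{00})=-\nu\la X,\gamma_i(X)\ra .
$$
Substituting in (\ref{rho}) gives
$$
\rho(\ell_i)f=L_if+\frac k\nu\tr(A_iB_i)f,\qquad
\rho(X/t_i)^2f=J_i(X)^2f-k\la X,\gamma_i(X)\ra f .
$$
The theorem now follows from Proposition \ref{sug}.
\end{proof}

\begin{prop}\label{sections}
Fix the curve and a long root vector $X$. Let $\sigma=\theta^{k/\nu}f$ be a section of $\cL^k$ on $\cB-\Theta$. Put $f_{-1}=0$, $f_0=f$ and
$$
f_{m+1}=J_1(X)f_m-m(k-m+1)\la X,\gamma_1(X)\ra f_{m-1}.
$$
Then $\sigma$ extends to $\cB$ if and only if $f_{k+1}=0$ on $\cZ$.
\end{prop}

\begin{proof}
By the previous proof, on the locus of flat frames $J_1(X)$ is the sum of $\widehat{X/t_1}$, of the change of frame by $\gamma_1(X)t_1+O(t_1^2)$, and of changes of frame at the other points. The function $\chi$ vanishes there on each of these terms. Induction with (\ref{null}) shows that $f_m$ is the restriction of $\theta^{-k/\nu}\rho(X/t_1)^m\sigma$ to flat frames.

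For $m=k+1$, formula (\ref{null}) shows that this function depends only on the values of the frames at the $p_j$. So it vanishes identically if and only if $f_{k+1}=0$. Now apply Lemma \ref{integrable}.
\end{proof}

\subsubsection{Other determinants}\label{degree}
The computation in Theorem \ref{main} does not use that $G$ is simply connected, provided $\cL^k$ is read as a local power of the determinant bundle. It is also unchanged if $\kappa$ is twisted by a line bundle $\eta$ of finite order, trivialized by horizontal sections.

Take $G=PGL_m$ and $V=\g$. The stack of rank $m$ bundles with any fixed determinant is \'etale over a component of $\cB$. That component contains a flat bundle with finite abelian monodromy. Its adjoint bundle is a sum of line bundles of degree zero, so it lies outside $\Theta$ for a suitable $\eta$. Thus (\ref{D}) gives the heat operator in every rank and degree.

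\subsubsection{Examples}
Suppose that $\sum_aX_a^2$ acts on $V$ by a scalar $c$. Then (\ref{D}) becomes
$$
D_i=L_i-\frac1{4(k+h)}\sum_aJ_i(X_a)^2+\frac{k}{\nu(k+h)}\,\Lambda_i,
$$
$$
\Lambda_i=(k+h-c)\tr(A_iB_i)+\sum_a\tr\big((X_av_iB_iu_i)^2\big).
$$

For $G=SL_r$ the matrix $v_iB_iu_i$ is scalar on $\cZ$, and we find
$$
\Lambda_i=\Big(k+\frac1r\Big)\tr(A_iB_i)+\Big(1-\frac1{r^2}\Big)\big(\tr v_iB_iu_i\big)^2 .
$$
For $X$ nilpotent of rank one we have $\la X,\gamma_1(X)\ra=0$ on $\cZ$. So the theta functions of level $k$ are the $\theta^kf$, where $f$ is a $GL(W)\times G^n$-invariant polynomial with $J_1(X)^{k+1}f=0$ on $\cZ$. For $r=g=2$ these $f$ are the polynomials of degree at most $k$ on the affine space $\PP^3-\Theta$.

For the standard representation of $Sp_r$ or $SO_r$ the Szeg\H o kernel is skew. Then $R_{00}\in\g$, so $v_iB_iu_i=0$ on $\cZ$. We get $\Lambda_i=(k+\frac12)\tr(A_iB_i)$ for $Sp_r$, and $\Lambda_i=(k-1)\tr(A_iB_i)$ for $SO_r$ with $r\geq5$. In the last case $D_i1=0$ at level one. So the Pfaffian $\theta^{1/2}$ is projectively flat, in agreement with a theorem of Belkale \cite{Bel}.

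\section{The matrices of the connection}\label{secmat}

\subsection{}
We now evaluate the operators $\widehat D_i$ on a family of modifications of the trivial bundle. The family is chosen so that sections of $\cL^k$ become polynomials of bounded degree, and so that the Green's kernel is given by a geometric series.

\subsection{Definitions}

\subsubsection{The polynomials}
The long root vectors span an ideal of $\g$, so there is a basis $\{e_b\}$ of $\g$ consisting of long root vectors. Let $\{e^b\}$ be the dual basis. For each $b$ choose a divisor $\Delta_b=q_{b,1}+\dots+q_{b,g}$ with $H^1(\cO_C(\Delta_b))=0$. For $\alpha=(b,l)$ write $q_\alpha=q_{b,l}$ and $e_\alpha=e_b$.

We require the $q_\alpha$ to be distinct from each other and from the $p_i$, and $x(q_\alpha)$ to be finite and constant on $S$. This can be arranged \'etale locally near any point of $S$. Put $t_\alpha=x-x(q_\alpha)$.

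We add the $q_\alpha$ to the points at which bundles are framed. Everything in Section \ref{secheat} remains valid, and by (\ref{chi}) the operators $\widehat D_i$ do not change. Let $o:S\to\hB$ be the trivial bundle with its constant frames. For a section $\sigma$ of $\cL^k$ on $\hB$ we define a power series in variables $s_\alpha$:
$$
f_\sigma(s)=\Big(\theta^{-k/\nu}\exp\big(\textstyle\sum_\alpha s_\alpha e_\alpha(-1)\big)\sigma\Big)(o).
$$
Here $e_\alpha(-1)$ acts at $q_\alpha$. Let $U_k\subset\CC[s]$ be the space of polynomials of degree at most $k$ in each $s_\alpha$. By Lemma \ref{integrable}, $f_\sigma\in U_k\otimes\cO_S$ for $\sigma\in\cV_k$. Let $\mathsf T:\CC[[s]]\to U_k$ be the projection which discards all other monomials.

\subsubsection{The operators}\label{ops}
Fix $i$. For general $p\in C$, let $\omega_b(p)$ be the differential with simple poles at $p$ and $p_i$, of residues $-1$ and $1$, which vanishes on $\Delta_b$. It is obtained from any differential with these poles by subtracting a holomorphic one, by Cramer's rule. For a collection $\pi$ of $\g$-valued polar parts at $p_i$ and the $q_\alpha$, put
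$$
(\sC\pi)(p)=\sum_be_b\sum_{q\in\{p_i,q_\alpha\}}\Res_q\la e^b,\pi\ra\,\omega_b(p).
$$
This is the unique rational function with constant term zero at $p_i$ whose polar parts are $\pi$ modulo $\bigoplus_\alpha\CC e_\alpha/t_\alpha$.

Let $\Phi$ be a $\g$-valued function with poles at $p_i$ and the $q_\alpha$ only. Its expansion at $q_\alpha$ gives a series
$$
\Phi_\alpha=\Ad\big(e^{-s_\alpha e_\alpha/t_\alpha}\big)\Phi
=\Phi-\frac{s_\alpha}{t_\alpha}[e_\alpha,\Phi]-\frac{s_\alpha^2}{t_\alpha^2}\la e_\alpha,\Phi\ra e_\alpha .
$$
We define, $\CC[[s]]$-linearly,
$$
\sK\Phi=\sC\big(\mbox{polar parts of the }\Phi-\Phi_\alpha\big).
$$
Since $\sK\equiv0$ modulo $(s)$, for $Y\in\g$ and for each $a$ we can form
$$
\Phi^Y=\sum_{m\geq0}\sK^mY,\qquad\Phi^{a}=\sum_{m\geq0}\sK^m\sC(X_a/t_i).
$$
These series are rational in $s$. Indeed, $\sK$ acts on the finite dimensional space of functions with at most a simple pole at $p_i$ and with polar parts in $[e_\alpha,\g]t_\alpha^{-1}+\CC e_\alpha t_\alpha^{-2}$ at the $q_\alpha$.

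Let $\Phi$ be one of these series. The polar part of $(1-\sK)\Phi$ at $q_\alpha$ is a multiple of $e_\alpha/t_\alpha$. Hence the polar part of $\Phi_\alpha$ has the form $c_\alpha(s)e_\alpha/t_\alpha$. Write $[\varphi]_q$ for the coefficient of the first power of the local coordinate in the expansion of $\varphi$ at $q$. We put
$$
\sJ(\Phi)=\sum_\alpha\Big(c_\alpha\frac\partial{\partial s_\alpha}+k\,s_\alpha\big[\la e_\alpha,\Phi\ra\big]_{q_\alpha}\Big),
$$
and finally
\begin{equation}\label{M}
M_i=\frac14\,\mathsf T\circ\sum_a\Big(\sJ(\Phi^a)^2-k\big[\la X_a,\Phi^a\ra\big]_{p_i}\Big)\Big|_{U_k}.
\end{equation}
Only the terms $\sK^m$ with $m\leq kg\dim G+2$ contribute to (\ref{M}), so $M_i$ is a finite sum.

\subsection{Results}

\begin{lem}\label{ward}
Let $\Phi$ be one of the series of \ref{ops}. Let $\sigma$ be a section on $\hB$ which is invariant under changes of frame at all points except possibly $p_i$. Let $\Phi\sigma$ denote the action of the expansion of $\Phi$ at $p_i$, through the operators $X(m)$. Then
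$$
f_{\Phi\sigma}=-\sJ(\Phi)f_\sigma .
$$
\end{lem}

\begin{proof}
Let $\xi$ be the sum of the expansions of $\Phi$ at all framed points. The vector field $\hat\xi$ vanishes at $o$, since $\Phi$ is an infinitesimal automorphism of the trivial bundle on the punctured curve. Also $\chi(\xi)$ vanishes at $o$, since there $\Gamma$ acts as the identity on the factor $V$ and $\g$ is traceless. So $\rho(\xi)\sigma'$ vanishes at $o$ for every section $\sigma'$.

Apply this to $\sigma'=\exp(\sum s_\alpha e_\alpha(-1))\sigma$. By (\ref{comm}), at $q_\alpha$ we have the identity of operators
\begin{equation}\label{conj}
\Phi\,e^{s_\alpha e_\alpha(-1)}
=e^{s_\alpha e_\alpha(-1)}\Big(\Phi_\alpha+k\,s_\alpha\big[\la e_\alpha,\Phi\ra\big]_{q_\alpha}\Big).
\end{equation}
The regular part of $\Phi_\alpha$ kills $\sigma$, and its polar part contributes $c_\alpha\partial f_\sigma/\partial s_\alpha$. The point $p_i$ contributes $f_{\Phi\sigma}$, and the other $p_j$ contribute nothing.
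\end{proof}

\begin{thm}\label{matrices}
Let $G$, $g\geq2$ and $k\geq1$ be arbitrary.
\begin{enumerate}
\item The map $\sigma\mapsto f_\sigma$ identifies $\cV_k$ with the subbundle of $U_k\otimes\cO_S$ with fibres
$$
\{f\in U_k:\ \sJ(\Phi^Y)f=0\ \mbox{ for all }Y\in\g\}.
$$
\item This subbundle is preserved by
$$
\dd-\frac1{k+h}\sum_iM_i\,\dd z_i,
$$
with $M_i$ as in (\ref{M}). The induced projective connection is Hitchin's.
\end{enumerate}
\end{thm}

\begin{proof}
We first prove (1), for a fixed curve. Let $\mathbf M$ be the tensor product over the $q_\alpha$ of the level $k$ modules induced from the trivial representation of $\g[[t_\alpha]]$, with generator $\mathbf 1$. Let $\mathfrak a$ be the Lie algebra of regular maps $C-\{q_\alpha\}\to\g$.

A global section $\sigma$ defines an $\mathfrak a$-invariant functional on $\mathbf M$: send $\mathbf 1$ to $\sigma$ and evaluate at $o$. By Lemma \ref{integrable} this functional factors through the integrable quotient of $\mathbf M$. It determines $\sigma$, because it determines the Taylor expansion of $\sigma$ at the trivial bundle. The space of $\mathfrak a$-invariant functionals on the integrable quotient has the same finite dimension as $H^0(\cB,\cL^k)$ (\cite{BL}, \cite{F2}, \cite{KNR}, \cite{LS}). So every such functional comes from a unique section.

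Let $\mathfrak a_0\subset\mathfrak a$ be the ideal of maps vanishing at $p_i$. The bundles $\cO_C(\Delta_b-p_i)$ have no cohomology, so
$$
\bigoplus_\alpha\g((t_\alpha))=\mathfrak a_0\ \oplus\ \bigoplus_\alpha\CC e_\alpha/t_\alpha\ \oplus\ \bigoplus_\alpha\g[[t_\alpha]] .
$$
By the Poincar\'e--Birkhoff--Witt theorem, $\mathbf M=U(\mathfrak a_0)\otimes\CC[e_\alpha(-1)]$. Hence the $\mathfrak a_0$-invariant functionals $\psi$ on $\mathbf M$ correspond bijectively to the power series
$$
f=\psi\big(\exp(\textstyle\sum s_\alpha e_\alpha(-1))\mathbf 1\big).
$$
For a constant $Y\in\g$, the functional $\psi\circ Y$ is again $\mathfrak a_0$-invariant. Since $\Phi^Y-Y\in\mathfrak a_0[[s]]$, formula (\ref{conj}) shows that its series is $\sJ(\Phi^Y)f$. So the equations in (1) say exactly that $\psi$ is $\mathfrak a$-invariant.

It remains to show that an $\mathfrak a$-invariant $\psi$ with $f\in U_k$ factors through the integrable quotient. Fix $\alpha$. Let $\mathbf N$ be the module generated by $w_0=e_\alpha(-1)^{k+1}\mathbf 1$ under the copy of $\g$ at $q_\alpha$. It is irreducible, and by (\ref{null}) it is killed by $t_\alpha\g[[t_\alpha]]$. The modules $\mathbf N$, for the various $\alpha$, generate the kernel of the map to the integrable quotient (\cite{Ka}, Corollary 10.4).

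For $w\in\mathbf N$ put $f_w=\psi(\exp(\sum s_\beta e_\beta(-1))w)$. Then
$$
f_{w_0}=\partial^{k+1}f/\partial s_\alpha^{k+1}=0 .
$$
Let $\tilde Y\in\g[[s]]$ be the constant term of $(\Phi^Y)_\alpha$. Invariance of $\psi$ and (\ref{conj}) give
$$
\sJ(\Phi^Y)f_w+f_{\tilde Yw}=0 .
$$
Since $\tilde Y\equiv Y$ modulo $(s)$, the elements $\tilde Y$ generate $\g[[s]]$ over $\CC[[s]]$. So $f_w=0$ implies $f_{Yw}=0$ for all $Y\in\g$, and hence $f_w=0$ for all $w\in\mathbf N$. Thus $\psi$ vanishes on $U(\mathfrak a_0)\,\CC[e_\beta(-1)]\,\mathbf N$, which is the submodule generated by $\mathbf N$. This proves (1).

\smallskip\noindent
(2)\quad Let $\sigma$ be a local section of $\cV_k$. At $p_i$ we have $\Phi^a=X_a/t_i+O(t_i)$. So by (\ref{comm}),
$$
\Phi^a\sigma=X_a(-1)\sigma,\qquad
\Phi^aX_a(-1)\sigma=X_a(-1)^2\sigma+k\big[\la X_a,\Phi^a\ra\big]_{p_i}\sigma .
$$
Two applications of Lemma \ref{ward} give
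$$
f_{X_a(-1)^2\sigma}=\Big(\sJ(\Phi^a)^2-k\big[\la X_a,\Phi^a\ra\big]_{p_i}\Big)f_\sigma .
$$
The operator $\rho(\ell_i)$ commutes with the $e_\alpha(-1)$, and $\hat\ell_i$ is tangent to the section $o$. Therefore $f_{\rho(\ell_i)\sigma}=(\partial/\partial z_i+\mu_i)f_\sigma$, where $\mu_i=\frac k\nu\chi(\ell_i)(o)$ is a function on $S$.

Both $f_\sigma$ and $f_{\widehat D_i\sigma}$ lie in $U_k\otimes\cO_S$, so they are unchanged by $\mathsf T$. We conclude that
$$
f_{\widehat D_i\sigma}=\Big(\frac\partial{\partial z_i}+\mu_i-\frac1{k+h}M_i\Big)f_\sigma .
$$
The scalar form $\sum\mu_i\dd z_i$ does not affect the projective connection, and Proposition \ref{sug} completes the proof.
\end{proof}

\begin{thebibliography}{KNR}

\bibitem[Ab]{Ab} R.~Abedin, {\it The $r$-matrix structure of Hitchin systems via loop group uniformization}, arXiv:2401.01327.

\bibitem[BL]{BL} A.~Beauville and Y.~Laszlo, {\it Conformal blocks and generalized theta functions}, Comm. Math. Phys. 164 (1994).

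\bibitem[BS]{BS} A.~Beilinson and V.~Schechtman, {\it Determinant bundles and Virasoro algebras}, Comm. Math. Phys. 118 (1988).

\bibitem[Bel]{Bel} P.~Belkale, {\it Orthogonal bundles, theta characteristics and the symplectic strange duality}, arXiv:0808.0863.

\bibitem[BB]{BB} D.~Ben-Zvi and I.~Biswas, {\it Theta functions and Szeg\H o kernels}, arXiv:math/0211441.

\bibitem[BF]{BF} D.~Ben-Zvi and E.~Frenkel, {\it Geometric realization of the Segal--Sugawara construction}, London Math. Soc. Lecture Note Ser. 308 (2004).

\bibitem[Be]{Be} D.~Bernard, {\it On the Wess--Zumino--Witten models on Riemann surfaces}, Nuclear Phys. B 309 (1988).

\bibitem[EF]{EF} B.~Enriquez and G.~Felder, {\it Commuting differential and difference operators associated to complex curves, I}, preprint (1998).

\bibitem[ER]{ER} B.~Enriquez and V.~Rubtsov, {\it Hecke--Tyurin parametrization of the Hitchin and KZB systems}, arXiv:math/9911087.

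\bibitem[F1]{F1} G.~Faltings, {\it Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem[F2]{F2} G.~Faltings, {\it A proof for the Verlinde formula}, J. Algebraic Geom. 3 (1994).

\bibitem[Fay]{Fay} J.~Fay, {\it The non-abelian Szeg\H o kernel and theta-divisor}, Contemp. Math. 136 (1992).

\bibitem[Fe]{Fe} G.~Felder, {\it The KZB equations on Riemann surfaces}, arXiv:hep-th/9609153.

\bibitem[GT]{GT} K.~Gaw\c edzki and P.~Tran-Ngoc-Bich, {\it Hitchin systems at low genera}, J. Math. Phys. 41 (2000).

\bibitem[GJ]{GJ} B.~van Geemen and A.~J.~de Jong, {\it On Hitchin's connection}, J. Amer. Math. Soc. 11 (1998); arXiv:alg-geom/9701007.

\bibitem[Hi]{Hi} N.~Hitchin, {\it Flat connections and geometric quantization}, Comm. Math. Phys. 131 (1990).

\bibitem[Ka]{Ka} V.~Kac, {\it Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

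\bibitem[Ko]{Ko} D.~Korotkin, {\it Solution of matrix Riemann--Hilbert problems with quasi-permutation monodromy matrices}, arXiv:math-ph/0306061.

\bibitem[KNR]{KNR} S.~Kumar, M.~S.~Narasimhan and A.~Ramanathan, {\it Infinite Grassmannians and moduli spaces of $G$-bundles}, Math. Ann. 300 (1994).

\bibitem[La]{La} Y.~Laszlo, {\it Hitchin's and WZW connections are the same}, J. Differential Geom. 49 (1998).

\bibitem[LS]{LS} Y.~Laszlo and C.~Sorger, {\it The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997).

\bibitem[LO]{LO} A.~Levin and M.~Olshanetsky, {\it Classical limit of the Knizhnik--Zamolodchikov--Bernard equations as hierarchy of isomonodromic deformations. Free fields approach}, arXiv:hep-th/9709207.

\bibitem[TUY]{TUY} A.~Tsuchiya, K.~Ueno and Y.~Yamada, {\it Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. 19 (1989).

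\end{thebibliography}
\end{document}
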